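\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tX}{\widetilde X}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Collision of bubbles for critical gKdV]{Collision of any number of bubbles at a finite point for the critical generalized Korteweg-de Vries equation}
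\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the mass critical generalized Korteweg-de Vries equation can blow up by concentrating solitons. In the known examples with several solitons, these escape to spatial infinity, and in the known examples of blowup at a finite point there is only one soliton. It was thus unknown whether several solitons can collapse at the same point. We prove that they can. For every $K\geq 2$, we construct a finite energy solution that blows up in finite time at exactly one point, where it concentrates $K$ times the mass of the ground state. The solitons have alternating signs and form strongly interacting pairs, whose collapse is driven by a prescribed residue.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
We study the amount of mass that can be concentrated at one point by a solution of the critical generalized Korteweg-de Vries equation (gKdV)
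\begin{equation}\label{gkdv}
\partial_t u+\partial_x(\partial_x^2u+u^5)=0,\qquad x\in\RR .
\end{equation}
The flow preserves the mass $\int u^2$ and the energy $E(u)=\int(\frac12u_x^2-\frac16u^6)$. It is invariant under translations, under $u\mapsto-u$, under $(t,x)\mapsto(-t,-x)$, and under the scaling $u\mapsto\lambda^{1/2}u(\lambda^3t,\lambda x)$, which does not change the mass.

By \cite{KPV}, the Cauchy problem is locally well-posed in $H^s(\RR)$ for every $s>0$. The time of existence is bounded below in terms of the $H^s$ norm of the data, the solution depends continuously on the data, and higher regularity persists.

The ground state $Q(x)=(3\sech^2(2x))^{1/4}$ solves $Q''+Q^5=Q$, has zero energy, and generates the soliton $Q(x-t)$. An $H^1$ solution with mass less than $\int Q^2$ is global \cite{We}. Above this threshold, singularities form by concentration of rescaled copies of $\pm Q$, called bubbles.

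\subsection{Blowup with one bubble}
Blowup near the threshold mass was first established in \cite{Me01,MM02}. For data close to $Q$ that decay on the right, Martel, Merle and Rapha\"el \cite{MMR1} showed that blowup at time $T$ occurs with the rate $\|u_x(t)\|_{L^2}\sim C|T-t|^{-1}$. Without such decay, every rate $|T-t|^{-\nu}$ with $\nu>\frac12$ is possible \cite{MMR3,Man}. A bubble of width $\lambda$ moves at speed $\lambda^{-2}$, so in all these regimes it reaches spatial infinity at the blow-up time.

Blowup at a finite point was discovered by Martel and Pilod, first for $\nu=\frac25$ in \cite{MP1}, and then for all $\nu\in(\frac37,\frac12)$, with a prescribed $H^1$ residue, in \cite{MP2}. These solutions contain one bubble.

\subsection{Blowup with several bubbles}
Combet and Martel \cite{CM} constructed solutions with any number of bubbles blowing up at the same finite time. These bubbles go to infinity and move apart from each other. Lan and Yuan \cite{LY1} constructed a pair of bubbles of opposite signs, at logarithmic rescaled distance, whose interaction causes blowup in infinite time, again at spatial infinity. See also \cite{LY2} for three strongly interacting solitons without blowup. To our knowledge, no example was known of two or more bubbles concentrating at the same finite point.

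\subsection{Main result}
We show that every number of bubbles can do so. We place the singularity at $(t,x)=(0,0)$ and approach it as $t\downarrow0$. The function $u(T-t,-x)$ then blows up forward in time. Set
\[
m=\frac14\int Q,\qquad
\ell_j=\begin{cases}5^{2/13}&\text{if $j=K$ and $K$ is odd,}\\ 1&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{th:1}
Let $K\ge2$, and let $r_0\in C_c^\infty(\RR)$ be equal to $30mx^2$ near $x=0$. Set $u^*=r_0$ if $K$ is even and $u^*=r_0\sign x$ if $K$ is odd. There exist $t_0>0$ and a solution $u\in C((0,t_0],H^1(\RR))$ of \eqref{gkdv} of the form
\[
u(t,x)=\sum_{j=1}^K\frac{(-1)^{j+1}}{\lambda_j^{1/2}(t)}\,Q\Big(\frac{x-\sigma_j(t)}{\lambda_j(t)}\Big)+\tilde u(t,x),
\]
where, as $t\downarrow0$,
\[
\lambda_j(t)\sim\ell_j(13t)^{\frac6{13}},\qquad \sigma_j(t)\sim\ell_j^{-2}(13t)^{\frac1{13}},\qquad
\|\tilde u(t)-u^*\|_{L^2}+t^{\frac6{13}}\|\partial_x\tilde u(t)\|_{L^2}\to0,
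\]
and, for $1\le j<K$,
\[
\frac{\sigma_j-\sigma_{j+1}}{\lambda_j}=\frac{10}{13}|\log t|+O(1)\quad(j\text{ odd}),\qquad
\frac{\sigma_j-\sigma_{j+1}}{\lambda_j}\gtrsim\frac{t^{-\frac3{13}}}{|\log t|}\quad(j\text{ even}).
\]
Moreover, $u(t)\to u^*$ in $H^1(|x|>d)$ for every $d>0$. In particular, $u$ blows up at the single point $x=0$, with $\|\partial_xu(t)\|_{L^2}\sim C_Kt^{-6/13}$ for some $C_K>0$, and in the sense of measures
\[
u^2(t)\rightharpoonup K\|Q\|_{L^2}^2\,\delta_{x=0}+(u^*)^2 .
\]
\end{theorem}

\begin{remark}
The mass of $u$ is $K\|Q\|_{L^2}^2+\|r_0\|_{L^2}^2$, and $\|r_0\|_{L^2}$ can be taken arbitrarily small. Together with \cite{MP2} for $K=1$, the theorem shows that every positive integer multiple of the ground state mass is concentrated at a point by some $H^1$ solution. We do not address the converse question of whether other values are possible.
\end{remark}

\subsection{Comparison with other models}
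For the two-dimensional cubic Schr\"odinger equation, Martel and Rapha\"el \cite{MR} obtained the collapse of $K$ bubbles at one point by placing them on a regular polygon and applying the pseudo-conformal transformation. Collisions of bubbles are also known for the Keller-Segel system \cite{CGMN} and for the critical Hartree equation \cite{SW}. Equation \eqref{gkdv} has no pseudo-conformal invariance, and no spatial symmetry exchanges its bubbles. They all move in the same direction at unbounded speed, and each one travels in the wake of those ahead of it.

\subsection{Sketch of the proof}
The discussion in this subsection is formal. As shown in \cite{MP1,MP2}, a soliton of bounded energy moving on a background $r_0$ can reverse the sign of the background, and its scale then obeys
\[
\frac{d}{d\sigma}\lambda^{1/2}=\frac{r_0(\sigma)}{2m}.
\]
When $K$ is odd, we use this regime for the last bubble.

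The other bubbles come in pairs of opposite signs, at logarithmic rescaled distance as in \cite{LY1}. The two members of a pair exchange an unbounded amount of energy, and at main order the pair leaves the background unchanged. The main new point is that it then obeys a different law, of second order,
\[
\frac{d^2\lambda}{d\sigma^2}=\frac{r_0'(\sigma)}{2m}\,\lambda^{1/2}.
\]
For $r_0=30mx^2$ this has the solution $\lambda=\sigma^6$, and $\dot\sigma=\lambda^{-2}$ gives $\sigma=(13t)^{1/13}$.

All pairs follow this same trajectory at main order, so we need a way to keep them apart. We use the total energy of each pair, which is almost conserved and shifts its position by an amount of order $\sigma^3/|\log\sigma|$. This is much larger than $\lambda$. Thus pairs with different energies stay well separated and still reach the origin together.

The law of a pair is derived from its local energy and from an exact identity for an $L^1$-type functional, of the kind used in \cite{BSS,MM01}. This requires only a first order profile, which is defined in Section~\ref{S:2}. The law itself is obtained in Section~\ref{S:3}. In Sections~\ref{S:4} and~\ref{S:5}, we solve the equation starting from times $t_n\downarrow0$ and control the remainder by a version of the virial-energy functional of \cite{MMR1}. Each pair has one unstable direction, which we handle by a topological argument as in \cite{CMM}. In Section~\ref{S:6}, we pass to the limit by the compactness method of \cite{Me90,Ma05}.

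\subsection{Notation}\label{S:not}
We write $(\cdot,\cdot)$ for the $L^2$ scalar product, $\Lambda=\frac12+y\partial_y$ and $L=-\partial_y^2+1-5Q^4$. The space $\cY$ consists of the smooth functions each of whose derivatives (including the function itself) is bounded by a polynomial times $e^{-|y|}$. With $\gamma=2\sqrt3$, we have
\begin{equation}\label{Qasym}
Q(y)=\gamma^{1/2}e^{-|y|}+O(e^{-5|y|}),\qquad \int Q^5e^{\pm y}=\int(Q-Q'')e^{\pm y}=2\gamma^{1/2}.
\end{equation}
We use the following functions of time:
\[
\tau=(13t)^{\frac1{13}},\qquad \lambda_*=\tau^6,\qquad h=\tau^5,\qquad \eta=\tau^{7.3},\qquad Z=\log\frac{\gamma}{84m^2h^2},\qquad \mu=\frac{\tau^2}Z .
\]
Note that $h^2\ll\eta\ll h$ and $Z=10|\log\tau|+O(1)$. We set $D=\tau\frac d{d\tau}=\tau^{13}\frac d{dt}$, so that $DZ=-10$.

Time is restricted to $(0,t_0]$, and $t_0$ will be decreased finitely many times. Constants may depend on $K$ and $r_0$. We write $\tO(g)$ for a quantity bounded by $CZ^C|g|$, and $o(1)$ for a quantity that tends to $0$ as $t\downarrow0$, uniformly in all other variables.

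Some estimates are written in \emph{normalized units}. This means that, at the time $t_1$ under consideration, we apply the scaling symmetry with the constant factor $\lambda_*(t_1)$. At that time we then have $\lambda_*=1$, $\dot\lambda_*=6h$ and $\dot Z=-10h$, while $\tau,h,\eta,Z$ keep their values.

\section{Blow-up profile}\label{S:2}

\subsection{The linearized operator}
We will use the identities
\[
LQ'=0,\quad L\Lambda Q=-2Q,\quad (Q,\Lambda Q)=0,\quad (Q',y\Lambda Q)=\|\Lambda Q\|_{L^2}^2,\quad \int\Lambda Q=-2m .
\]
Define the virial form $H(g)=\int\big(3g_y^2+g^2-5Q^4g^2+20yQ'Q^3g^2\big)$.

\begin{lemma}[{\cite[Proposition 4]{MM00}, \cite[Lemmas 2.1 and 3.4]{MMR1}}]\label{le:coer}
There exists $\kappa>0$ such that, for all $g\in H^1(\RR)$,
\[
\min\{(Lg,g),H(g)\}\ge\kappa\|g\|_{H^1}^2-\kappa^{-1}\big[(g,Q)^2+(g,\Lambda Q)^2+(g,y\Lambda Q)^2\big].
\]
\end{lemma}

This is equivalent, by orthogonal projection, to coercivity when the three scalar products vanish. Next, we adjust the non-localized profiles of \cite{MMR1,MP1} to our orthogonality conditions.

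\begin{lemma}\label{le:V}
There exist $\alpha\in\RR$, an odd function $A$ with $A'\in\cY$ and $A(\pm\infty)=\pm m$, and an even function $\Theta$ with $\Theta-m\in\cY$, such that for all $b,c\in\RR$ the function $V=bA+c\Theta$ satisfies
\begin{gather}
(LV)'=-b\Lambda Q-\alpha cQ',\qquad (V,\Lambda Q)=(V,y\Lambda Q)=0,\qquad (V,Q)=m^2c,\label{V1}\\
10(Q^3V^2,Q')-\alpha c(V,Q')=2m^2bc.\label{V2}
\end{gather}
\end{lemma}

\begin{proof}
By \cite[Lemma 2.2]{MP1}, there exist an even function $R\in\cY$ with $L(1+R)=1$, and an odd function $A_1$ with $A_1'\in\cY$, $(LA_1)'=\Lambda Q$ and $A_1(\pm\infty)=\mp m$. Set $A=-A_1+\alpha_1Q'$ and $\Theta=m(1+R)+\frac\alpha2\Lambda Q$, and choose $\alpha_1,\alpha$ so that $(A,y\Lambda Q)=(\Theta,\Lambda Q)=0$. Then $L\Theta=m-\alpha Q$ and $(\Theta,Q)=-\frac12(L\Theta,\Lambda Q)=m^2$. With parity, this gives \eqref{V1}.

Let $[V^2]=V^2(+\infty)-V^2(-\infty)=4m^2bc$. The definition of $L$ gives $\int V'LV=\frac12[V^2]+10(Q^3V^2,Q')$. Integration by parts and \eqref{V1} give $\int V'LV=[V^2]+\alpha c(V,Q')$. This proves \eqref{V2}.
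\end{proof}

\subsection{Definition and properties of the profile}
As in \cite{MP2}, the background is an exact solution. Let $r$ be the smooth solution of \eqref{gkdv} with $r(0)=r_0$. Then $\|r(t)-r_0\|_{C^k}\le C_kt$ for all $k$.

Bubbles are numbered from right to left and have signs $\iota_j=(-1)^{j+1}$. Let $\cP$ be the set of odd $j<K$. For $j\in\cP$, the bubbles $j$ and $j+1$ form a \emph{pair}, with \emph{leader} $j$ and \emph{follower} $j+1$. If $K$ is odd, bubble $K$ is called \emph{single}.

The parameters of the profile are $(\lambda_j,\sigma_j)_{1\le j\le K}$ and $(c_j)_{j\in\cP}$. We set
\[
y_j=\frac{x-\sigma_j}{\lambda_j},\qquad Y_j=\frac{x-\sigma_j}{\lambda_*},\qquad Q_j=\iota_j\lambda_j^{-1/2}Q(y_j),\qquad \cT_jg(y)=\iota_j\lambda_j^{1/2}g(\sigma_j+\lambda_jy).
\]
For odd $j$, let $a_j=30\lambda_j^{1/2}\sigma_j^2$. For $j\in\cP$, let
\[
z_j=\frac{\sigma_j-\sigma_{j+1}}{\lambda_j},\quad \nu_j=\log\frac{\lambda_j}{\lambda_{j+1}},\quad q_j=\frac{2\gamma}{m^2}e^{-z_j},\quad b_j=b_{j+1}=a_j-c_j,\quad c_{j+1}=-c_j .
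\]
For a single bubble, let $b_K=a_K$ and $c_K=0$. In all cases, $V_j=b_jA+c_j\Theta$. When we discuss one pair, $\lambda,\sigma,a,b,c,z,\nu,q$ without index refer to its leader. Note that $y_{j+1}=e^\nu(y_j+z)$ and $q=168h^2e^{Z-z}$.

The profile is
\begin{equation}\label{W}
W=\bar r+\sum_{j=1}^KQ_j+\sum_{j\in\cP}\lambda_j^{-1/2}\Big[b_j\big(A(y_j)-A(y_{j+1})\big)+c_j\big(\Theta(y_j)+\Theta(y_{j+1})-2m\big)\Big],
\end{equation}
where $\bar r=r$ if $K$ is even and $\bar r=rA(y_K)/m$ if $K$ is odd. Each bracket decays exponentially on both sides of its pair.

We say that the parameters are \emph{admissible} if
\begin{equation}\label{adm}
\begin{aligned}
&\lambda_j=(\ell_j+o(1))\tau^6,\quad \sigma_j=(\ell_j^{-2}+o(1))\tau &&(1\le j\le K),\\
&|c_j|\lesssim h,\quad |z_j-Z|\le1,\quad |\nu_j|\le Z^2h&&(j\in\cP),\\
&\sigma_j-\sigma_{j+2}\ge\tau^4&&(j\text{ odd},\ j\le K-2).
\end{aligned}
\end{equation}
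This is assumed in the rest of this section and in Section~\ref{S:3}. It implies $|a_j|+|b_j|\lesssim h$ and $q_j\lesssim h^2$.

Seen from bubble $j$, its partner is $-\bar Q_j$, where
\[
\bar Q_j(y)=e^{\nu/2}Q(e^\nu(y+z))\ \text{ for a leader},\qquad \bar Q_j(y)=e^{-\nu/2}Q(e^{-\nu}y-z)\ \text{ for a follower}.
\]
For a single bubble, $\bar Q_K=0$.

\begin{lemma}\label{le:loc}
The following estimates hold for $|y|\le Z^2$, as do the same bounds for $y$-derivatives of any fixed order. For odd $j$,
\begin{equation}\label{loc1}
\cT_jW=Q-\bar Q_j+\rho_j+\tO(h^2),
\end{equation}
where $\rho_K=V_K$ for a single bubble, and for a leader
\[
\rho_j(y)=ma+b\big(A(y)-A(y+z)\big)+c\big(\Theta(y)+\Theta(y+z)-2m\big).
\]
For all $j$,
\begin{equation}\label{loc2}
\cT_jW=Q-\bar Q_j+V_j+\tO\big(\min(h,h^2e^{|y|/2})\big),\qquad |\bar Q_j|\lesssim\min(1,h^2e^{|y|}).
\end{equation}
\end{lemma}

\begin{proof}
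Let $j$ be odd and $|y|\le2Z^2$. Since $\lambda_j/\sigma_j\lesssim h$ and $\lambda_j^{1/2}t\lesssim\tau^{16}$,
\[
\lambda_j^{1/2}r(t,\sigma_j+\lambda_jy)=ma_j+\tO(h^2).
\]
The bubbles other than $j$ and its partner are at rescaled distance $\gtrsim\tau^{-2}$, so their contribution is smaller than any power of $\tau$. Replacing $y_{j+1}$ by $y+z$ in the bracket of \eqref{W} costs $\tO(h^2)$. This proves \eqref{loc1}.

For a pair, $a=b+c$ gives
\begin{align*}
\rho_j(y)-V_j(y)&=b\big(m-A(y+z)\big)+c\big(\Theta(y+z)-m\big),\\
-\rho_j(y-z)-V_{j+1}(y)&=-b\big(m+A(y-z)\big)-c\big(\Theta(y-z)-m\big).
\end{align*}
Both expressions are $\tO(h\min(1,h^2e^{|y|}))$, and $\min(1,h^2e^{|y|})\le he^{|y|/2}$. The bound on $\bar Q_j$ follows from $e^{-z}\lesssim h^2$ and $|\nu|Z^2\le1$. This proves \eqref{loc2}.
\end{proof}

\subsection{Estimate for the error term}
For parameters of class $C^1$ in time, define
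\[
\beta_j=\lambda_j^2\dot\lambda_j,\qquad \omega_j=\lambda_j^2\dot\sigma_j-1,\qquad \Psi=W_t+(W_{xx}+W^5)_x .
\]
Let $\vartheta=\sum_je^{-|Y_j|/2}$ and $\Sigma=\{x:\min_j|Y_j|\le10Z\}$.

\begin{proposition}\label{pr:Psi}
Assume that $|\beta_j|+|\omega_j|\lesssim h$ and $\lambda_*^3\dot c_j=\tO(h^2)$ for all $j$. Then, in normalized units,
\[
\Psi=-\sum_j\iota_j\lambda_j^{-7/2}\big[(\beta_j-b_j)\Lambda Q+(\omega_j-\alpha c_j)Q'\big](y_j)+\Psi^\flat,
\]
where $\|\Psi^\flat\|_{H^1(\Sigma)}=\tO(h^2)$ and $\|\Psi^\flat\|_{H^1(\RR\setminus\Sigma)}\lesssim h^{10}$.
\end{proposition}

\begin{proof}
On each component of $\RR\setminus\Sigma$, the function $W$ differs from one of the exact solutions $\pm r$ by $O(\vartheta)$, and so do its derivatives. Since $\|\vartheta\|_{L^2(\RR\setminus\Sigma)}\lesssim e^{-5Z}$, the second bound follows.

On $\Sigma$, set $W^\flat=W-\sum_jQ_j=O(h)$ and write
\begin{align*}
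\Psi={}&\sum_j\big[\partial_tQ_j+(\partial_x^2Q_j+Q_j^5)_x\big]+\Big[W^\flat_t+W^\flat_{xxx}+5\sum_j(Q_j^4W^\flat)_x\Big]\\
&+\partial_x\Big[W^5-\sum_j(Q_j^5+5Q_j^4W^\flat)\Big].
\end{align*}
The first sum equals $-\sum_j\iota_j\lambda_j^{-7/2}(\beta_j\Lambda Q+\omega_jQ')(y_j)$. The last term is $\tO(h^2)$, since each monomial in it contains $(W^\flat)^2$ or a product $Q_iQ_j$ with $i\ne j$.

For the middle term, note that $\lambda_j^3\dot a_j=\frac12\beta_ja_j+60\lambda_j^{3/2}\sigma_j(1+\omega_j)=O(h^2)$, so that $\dot b_j=\tO(h^2)$. Also $r_t=O(\tau^{21})$ in normalized units. Hence, by Lemma~\ref{le:loc} and up to errors $\tO(h^2)$,
\[
W^\flat_t+W^\flat_{xxx}=\sum_j\iota_j\lambda_j^{-7/2}(V_j'''-V_j')(y_j),\qquad Q_j^4W^\flat=\iota_j\lambda_j^{-5/2}(Q^4V_j)(y_j).
\]
The middle term is therefore $-\sum_j\iota_j\lambda_j^{-7/2}(LV_j)'(y_j)+\tO(h^2)$, and we conclude by \eqref{V1}. All these bounds are preserved by differentiation in $x$, and $|\Sigma|\lesssim Z$.
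\end{proof}

\section{Modulation close to the blow-up profile}\label{S:3}

\subsection{Expansion of local quantities}
We consider functions $u=W+\e$ with
\begin{equation}\label{eps}
\|\e\|_*:=\big(\|\e\|_{L^2}^2+\lambda_*^2\|\e_x\|_{L^2}^2\big)^{1/2}\le\eta .
\end{equation}
Set
\[
w_j=\cT_ju,\quad v_j=w_j-Q,\quad \e_j=\cT_j\e,\quad p_j=m^{-2}(v_j,Q),\quad N(v)=(Q+v)^5-Q^5-5Q^4v .
\]
Then $w_j$ is uniformly bounded and $\|\e_j\|_{L^\infty}\lesssim\|\e_j\|_{H^1}\lesssim\eta$.

Fix a smooth function $\chi:\RR\to[0,1]$, equal to $1$ on $[-5,5]$ and supported in $[-6,6]$. Let $\Phi(y)=\int_0^y\Lambda Q$, which is odd with $\Phi(\pm\infty)=\mp m$. Define
\begin{align*}
\cE_j&=\int\Big(\frac12u_x^2-\frac16u^6\Big)\chi\Big(\frac{Y_j}Z\Big)dx&&(j\text{ odd}),\\
J_j&=\int u\,\big(\Phi(y_j)-\Phi(y_{j+1})\big)\,dx,\qquad I_j=\frac{J_j}{m^2\lambda_j^{1/2}}&&(j\in\cP).
\end{align*}

We write $\Pi_1$ for a linear combination of $a,c$, and $\Pi_2$ for a linear combination of $a^2,ac,c^2,q$. Their coefficients are \emph{universal constants}, which may change from line to line. Their values will not matter, but it is essential that they do not depend on $z$, on time, or on the pair.

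\begin{lemma}\label{le:static}
Assume \eqref{eps}. For all $j$ and every fixed $g\in\cY$,
\begin{align}
(v_j,g)&=(V_j,g)+(\e_j,g)+\tO(h^2),\label{lin}\\
(N(v_j),g)&=10(Q^3V_j^2,g)-(\bar Q_j^5,g)+\tO(h\eta).\label{nonlin}
\end{align}
For $j\in\cP$ and $i\in\{j,j+1\}$, up to errors $\tO(h^3)$,
\begin{equation}\label{inter}
\begin{gathered}
(\bar Q_i,Q)=\tfrac12m^2zq+\Pi_2,\qquad (\bar Q_i^5,\Lambda Q)=-m^2zq+\Pi_2,\\
(\bar Q_j^5,Q)=m^2q,\qquad(\bar Q_j^5,Q')=m^2q .
\end{gathered}
\end{equation}
Moreover,
\begin{align}
I_j&=2\nu+2z(a-2b)+\Pi_1+\tO(\eta),\label{I}\\
m^{-2}\lambda_j^2\cE_j&=-p_j-e^{2\nu}p_{j+1}-\tfrac12zq+\Pi_2+\tO(h\eta).\label{E}
\end{align}
For a single bubble, $m^{-2}\lambda_K^2\cE_K=-p_K+\tO(h^2)$.
\end{lemma}

\begin{proof}
In all the integrals below, the region $|y|>Z^2$ contributes less than any power of $\tau$.

\smallskip\noindent\emph{Proof of \eqref{lin} and \eqref{nonlin}.}
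Estimate \eqref{lin} follows from \eqref{loc2}. Next, write $v_j=-\bar Q_j+\tilde v$, where $\tilde v=\tO(h)$, and expand $N(v_j)=10Q^3v_j^2+10Q^2v_j^3+5Qv_j^4+v_j^5$. Apart from $-\bar Q_j^5$, each monomial containing $\bar Q_j$ has a factor $\bar Q_j\tilde v$ or a factor $Q\bar Q_j^2$. Since $\int\bar Q_j|g|=\tO(h^2)$ and $Q\bar Q_j\lesssim h^2$, it contributes $\tO(h^3)$. The other monomials contribute $10(Q^3\tilde v^2,g)+\tO(h^3)$. By \eqref{loc2}, replacing $\tilde v$ by $V_j$ costs $\tO(h\eta)$.

\smallskip\noindent\emph{Proof of \eqref{inter}.}
Replacing $\nu$ by $0$ costs $\tO(h^3)$, and by parity it then suffices to treat the leader. By \eqref{Qasym}, up to errors $\tO(h^3)$,
\[
\int Q(y+z)Q(y)\,dy=2\gamma^{1/2}e^{-z}\int_{-z/2}^\infty Q(y)e^{-y}\,dy=(\gamma z+C)e^{-z}
\]
with a universal constant $C$. In the three other integrals we may replace $Q$ and $Q'$ by $\gamma^{1/2}e^y$, and $\Lambda Q$ by $\gamma^{1/2}(\frac12+y)e^y$. After translating by $z$ and using \eqref{Qasym}, we find $2\gamma e^{-z}$ in the first two cases and $(-2\gamma z+C)e^{-z}$ in the third. Recall that $2\gamma e^{-z}=m^2q$.

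\smallskip\noindent\emph{Proof of \eqref{I}.}
We have $m^2I_j=\int w_j\Xi\,dy$, where $\Xi(y)=\Phi(y)-\Phi(e^\nu(y+z))$. We insert \eqref{loc1}. Since $\Phi$ is odd and $\int Q=4m$,
\[
\int(Q-\bar Q_j)\,\Xi=4m^2(1-e^{-\nu/2})+\tO(h^2)=2m^2\nu+\tO(h^2).
\]
For $y>-z/2$, we have $\rho_j\Xi=V_j(\Phi+m)+\tO(h^2)$. The function $V_j(\Phi+m)$ converges exponentially to $0$ at $+\infty$ and to $2m^2(c-b)$ at $-\infty$. This half-line therefore contributes $m^2z(c-b)+\Pi_1+\tO(h^2)$. The other half-line gives the same contribution, because for $\nu=0$ both $\rho_j$ and $\Xi$ are even about $-z/2$. Finally, $c-b=a-2b$ and $\int|\e_j\Xi|=\tO(\eta)$.

\smallskip\noindent\emph{Proof of \eqref{E}.}
Let $S=Q-\bar Q_j$ and $\tilde v=w_j-S$. On the support of the cut-off, $\tilde v=\rho_j+\tO(\eta)$ in $H^1$. Where the cut-off differs from $1$, the function $S$ and its derivatives are $O(h^6)$. Thus
\[
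\lambda^2\cE_j=E(S)-(S''+S^5,\tilde v)+\frac12\int\chi\,\big(\tilde v_y^2-5S^4\tilde v^2\big)+\tO(h^3).
\]
The quadratic term equals $\frac12\sum_{i=j}^{j+1}\int((V_i')^2-5Q^4V_i^2)+\tO(h\eta)=\Pi_2+\tO(h\eta)$. From $E(Q)=E(\bar Q_j)=0$ and $Q''+Q^5=Q$,
\[
E(S)=(Q,\bar Q_j)+(Q,\bar Q_j^5)+\tO(h^3).
\]
Next, $S''+S^5=Q-e^{2\nu}\bar Q_j+\tO(h^2)$ in $L^1$. The definition of $p_j,p_{j+1}$ gives
\[
(\tilde v,Q)=m^2p_j+(Q,\bar Q_j),\qquad -(\tilde v,\bar Q_j)=m^2p_{j+1}+(Q,\bar Q_j).
\]
Hence $(S''+S^5,\tilde v)=m^2(p_j+e^{2\nu}p_{j+1})+2(Q,\bar Q_j)+\tO(h^3)$, and \eqref{E} follows from \eqref{inter}. For a single bubble, the same computation applies with $S=Q$.
\end{proof}

\subsection{Modulation equations}
Now let $u=W+\e$ be an $H^\infty$ solution of \eqref{gkdv}, with admissible parameters of class $C^1$. We assume \eqref{eps}, the bound $|\cE_j|\lesssim1$ for odd $j$, and the relations
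\begin{equation}\label{ortho}
(v_j,\Lambda Q)=(v_j,y\Lambda Q)=0\quad(1\le j\le K),\qquad c_j=p_j\quad(j\in\cP).
\end{equation}
For a pair, the subscript $s$ denotes the derivative $\lambda^3\frac d{dt}$.

\begin{lemma}\label{le:mod}
For all $j$,
\begin{gather}
|(\e_j,Q)|+|(\e_j,\Lambda Q)|+|(\e_j,y\Lambda Q)|=\tO(h^2),\label{almost}\\
|\beta_j-b_j|+|\omega_j-\alpha c_j|\le C\|e^{-|y|/2}\e_j\|_{L^2}+\tO(h^2).\label{mod}
\end{gather}
For each pair,
\begin{align}
c_s&=2bc-q+\tO(h\eta),\label{cs}\\
z_s&=-2\nu-bz+2\alpha c+\tO(\eta),\label{zs}\\
I_s&=-\tfrac12bI-\nu c+zq+\Pi_2-2m^{-2}\lambda^2\cE+\tO(h\eta).\label{Is}
\end{align}
In particular, the assumptions of Proposition~\ref{pr:Psi} hold.
\end{lemma}

\begin{proof}
By \eqref{lin}, $p_j=O(h)$. Since $\lambda_j^2\lesssim h^2$, the expansions of $\cE_j$ in Lemma~\ref{le:static} give $p_j=c_j+\tO(h^2)$ for followers and for a single bubble. Now \eqref{almost} follows from \eqref{lin}, \eqref{V1} and \eqref{ortho}.

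The function $v_j$ satisfies
\begin{equation}\label{eqv}
\lambda_j^3\partial_tv_j=\partial_y\big(Lv_j-N(v_j)\big)+\beta_j\Lambda w_j+\omega_j\partial_yw_j .
\end{equation}
We pair it with $g\in\{\Lambda Q,y\Lambda Q\}$. By Lemma~\ref{le:static} and \eqref{V1},
\[
(\beta_j-b_j)(\Lambda Q,g)+(\omega_j-\alpha c_j)(Q',g)=(\e_j,Lg')+O\big(h(|\beta_j|+|\omega_j|)\big)+\tO(h^2).
\]
The matrix on the left is $\|\Lambda Q\|_{L^2}^2$ times the identity, and \eqref{mod} follows.

Pairing \eqref{eqv} with $Q$ for a leader gives $m^2c_s=(N(v_j),Q')-\omega_j(v_j,Q')$. Thus \eqref{cs} follows from \eqref{lin}--\eqref{inter}, \eqref{mod} and \eqref{V2}. Equation \eqref{zs} follows from \eqref{mod} and the identity $z_s=1+\omega_j-e^{2\nu}(1+\omega_{j+1})-\beta_jz$.

To prove \eqref{Is}, note that
\[
\partial_x\Phi(y_i)=\lambda_i^{-1}\Lambda Q(y_i),\qquad \partial_t\Phi(y_i)=-\lambda_i^{-3}(1+\omega_i+\beta_iy_i)\Lambda Q(y_i).
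\]
Since $(w_i,\Lambda Q)=(w_i,y\Lambda Q)=0$, the time derivative of the weight does not contribute to $\dot J_j$. We obtain the exact identity
\[
\dot J_j=\sum_{i=j}^{j+1}\lambda_i^{-5/2}\big(w_i''-w_i+w_i^5,\Lambda Q\big)=\sum_{i=j}^{j+1}\lambda_i^{-5/2}\big[2m^2p_i+(N(v_i),\Lambda Q)\big].
\]
By \eqref{nonlin} and \eqref{inter}, it gives
\[
I_s+\tfrac12\beta_jI=2\big(p_j+e^{5\nu/2}p_{j+1}\big)+2zq+\Pi_2+\tO(h\eta).
\]
We have $e^{5\nu/2}p_{j+1}=e^{2\nu}p_{j+1}-\frac12\nu c+\tO(h^3)$ and $(\beta_j-b)I=\tO(h\eta)$. Inserting \eqref{E} yields \eqref{Is}.
\end{proof}

\subsection{Blow-up law of a pair}
For a given pair, set
\begin{gather*}
\hat\sigma=\frac\sigma\tau,\qquad \hat\lambda=\frac\lambda{\tau^6},\qquad (\hat a,\hat b,\hat c)=\frac{(a,b,c)}h,\qquad \zeta=z-Z,\qquad \hat I=\frac I{hZ},\\
\theta=2\hat a-5\hat b-\hat I,\qquad k=\hat b+\frac\theta6,\qquad X=\big(\hat\sigma-1,\ \hat\lambda-1,\ k-6,\ \zeta,\ Z^{1/2}\theta\big).
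\end{gather*}
Here $\hat a=30\hat\lambda^{1/2}\hat\sigma^2$. At a given time, $X$ and $(\sigma,\lambda,c,z,I)$ determine each other. Let $\Omega=\diag(1,1,1,Z^{1/2},Z^{1/2})$ and $\mathbf f=m^{-2}(0,0,\frac13,0,2)$.

\begin{lemma}\label{le:law}
As long as $|X|\le\frac12$,
\begin{equation}\label{law}
DX=\Omega\Big(F(X)+F_1(\tau,X)+\mu\,\hat\lambda^{-1}\cE\,\mathbf f+\tO(\tau^{2.3})\Big),
\end{equation}
where
\[
F(X)=\begin{pmatrix}\hat\lambda^{-2}-\hat\sigma\\ \hat\lambda^{-2}k-6\hat\lambda\\ 30\hat\lambda^{-3/2}\hat\sigma-5k\\ \hat\lambda^{-3}X_5\\ \hat\lambda^{-3}\big(9\hat ak-12k^2-180\hat\lambda^{3/2}\hat\sigma-1008e^{-\zeta}\big)\end{pmatrix},
\]
and $F_1$ is a smooth function, the same for all pairs, with $\|F_1(\tau,\cdot)\|_{C^1(|X|\le1/2)}\lesssim Z^{-1/2}$.
\end{lemma}

\begin{proof}
In this proof, equalities hold up to $\tO(\eta/h)=\tO(\tau^{2.3})$, and $G$ denotes various universal smooth functions of $(\hat\sigma,\hat\lambda,k,\zeta,\theta,Z^{-1})$. By \eqref{I},
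\begin{equation}\label{nu}
2\nu/h=-Z(\hat b+\theta)+G .
\end{equation}
Since $D=\hat\lambda^{-3}h^{-1}\partial_s$, Lemma~\ref{le:mod} becomes
\begin{align*}
D\hat\sigma&=\hat\lambda^{-2}-\hat\sigma,\qquad D\hat\lambda=\hat\lambda^{-2}\hat b-6\hat\lambda,\qquad D\zeta=Z\hat\lambda^{-3}\theta+G,\\
D\hat a&=-5\hat a+\hat\lambda^{-3}\big(\tfrac12\hat a\hat b+60\hat\lambda^{3/2}\hat\sigma\big),\\
D\hat c&=-5\hat c+\hat\lambda^{-3}\big(2\hat b\hat c-168e^{-\zeta}\big),\\
D\hat I&=-5\hat I+\hat\lambda^{-3}\big(-\tfrac12\hat b\hat I+\tfrac12(\hat b+\theta)\hat c+168e^{-\zeta}\big)+Z^{-1}G-2m^{-2}\mu\hat\lambda^{-1}\cE .
\end{align*}
We differentiate $6k=3\hat a-\hat c-\hat I$ and $\theta=-3\hat a+5\hat c-\hat I$, and substitute $\hat c=\hat a-\hat b$, $\hat I=2\hat a-5\hat b-\theta$ and $\hat b=k-\theta/6$. This gives
\begin{align*}
Dk&=30\hat\lambda^{-3/2}\hat\sigma-5k+\theta G+Z^{-1}G+\tfrac13m^{-2}\mu\hat\lambda^{-1}\cE,\\
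D\theta&=\hat\lambda^{-3}\big(9\hat ak-12k^2-180\hat\lambda^{3/2}\hat\sigma-1008e^{-\zeta}\big)+\theta G+Z^{-1}G+2m^{-2}\mu\hat\lambda^{-1}\cE .
\end{align*}
Since $\theta=Z^{-1/2}X_5$ and $DZ=-10$, we obtain \eqref{law}.
\end{proof}

We have $F(0)=0$, because $1620-432-180-1008=0$. Moreover,
\[
F'(0)=\begin{pmatrix}M&0\\M_1&M_2\end{pmatrix},\qquad M=\begin{pmatrix}-1&-2&0\\0&-18&1\\30&-45&-5\end{pmatrix},\qquad M_2=\begin{pmatrix}0&1\\1008&0\end{pmatrix},
\]
for some constant matrix $M_1$. The characteristic polynomial of $M$ is $(x+13)(x^2+11x+15)$, so its eigenvalues are negative.

We use the following linear coordinates on $\RR^5$. Let $X^0=(X_1,X_2,X_3)$, and let $X^\pm$ be the components of $(X_4,X_5)+M_2^{-1}M_1X^0$ along fixed eigenvectors of $M_2$ for the eigenvalues $\pm\sqrt{1008}$. With $\varpi=\sqrt{1008Z}$, an equation $DX=\Omega(F'(0)X+\cR)$ becomes
\begin{equation}\label{diag}
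DX^0=MX^0+\cR^0,\qquad DX^\pm=\varpi\big(\pm X^\pm+\cR^\pm\big),
\end{equation}
where $\cR^0,\cR^\pm$ are linear in $(\cR,Z^{-1/2}X)$ with bounded coefficients.

\begin{lemma}\label{le:ref}
For some $\tau_1>0$, the equation $D\bar X=\Omega(F(\bar X)+F_1(\tau,\bar X))$ has a solution on $(0,\tau_1]$ such that $\bar X(\tau)\to0$ as $\tau\to0$.
\end{lemma}

\begin{proof}
We use \eqref{diag} with $\cR=F(X)-F'(0)X+F_1(\tau,X)$. In the variable $l=\log\tau\le l_1=\log\tau_1$, it suffices to solve
\begin{gather*}
X^0(l)=\int_{-\infty}^le^{(l-l')M}\cR^0\,dl',\qquad X^-(l)=\int_{-\infty}^l\varpi\,e^{-\int_{l'}^l\varpi}\,\cR^-\,dl',\\
X^+(l)=-\int_l^{l_1}\varpi\,e^{-\int_l^{l'}\varpi}\,\cR^+\,dl' .
\end{gather*}
These three integral operators are bounded, uniformly in $l_1$, on the space of continuous functions tending to $0$ at $-\infty$ with the sup norm. At $X=0$, the functions $\cR^0,\cR^\pm$ are $O(Z^{-1/2})$. On $|X|\le d$, their Lipschitz constants are $O(d+Z^{-1/2})$. The contraction principle applies in the ball of radius $d$, for $d$ small and then $\tau_1$ small.
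\end{proof}

We fix this solution $\bar X$ and compute the effect of the energy. Let $P=\diag(1,1,1,0,0)$. Since $M-2$ and $M_2$ are invertible, there is a unique $X^\sharp\in\RR^5$ with $(F'(0)-2P)X^\sharp=-\mathbf f$. Its first three components satisfy
\[
3X^\sharp_1=-2X^\sharp_2,\qquad X^\sharp_3=20X_2^\sharp,\qquad 205X^\sharp_2=\frac1{3m^2},\qquad\text{so that}\quad X_1^\sharp=-\frac2{1845m^2}.
\]
We choose the target energies
\[
e_j=1845m^2j\quad(j\in\cP),\qquad e_K=0\quad\text{for a single bubble}.
\]
For the pair with leader $j$, we define $\tX_j$ by
\begin{equation}\label{tX}
X=\bar X+\mu\big(e_jX^\sharp+\tX_j\big).
\end{equation}
The first component of $e_jX^\sharp$ is $-2j$. Finally, we set $U=(\tX_j^+)_{j\in\cP}$.

\section{Bootstrap setting}\label{S:4}

\subsection{Definition of a sequence of solutions}
Let $t_n\downarrow0$, and let $\xi\in\RR^\cP$ with $|\xi|\le2$. All estimates below are uniform in $n$ and $\xi$.

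We first choose the parameters at time $t_n$. For each pair, we prescribe $\tX_j^0=0$, $\tX_j^-=0$ and $\tX_j^+=\xi_j$. This determines $\sigma,\lambda,c,z$ and a target value of $I$. We define $\nu$ by \eqref{I} without its error term, so that $|\nu|\lesssim Zh$. For a single bubble, we take $\lambda_K=\ell_K\tau^6$ and $\sigma_K=\ell_K^{-2}\tau$. These parameters are admissible and define $W(t_n)$.

We look for $u(t_n)=W(t_n)+\e(t_n)$, with
\[
\e(t_n)=\sum_{j=1}^K\cT_j^{-1}\big(x_jQ+x_j'\Lambda Q+x_j''y\Lambda Q\big),
\]
such that the following $3K$ quantities vanish:
\[
(v_j,\Lambda Q),\ (v_j,y\Lambda Q)\quad(1\le j\le K),\qquad m^2(p_j-c_j)\quad(j\in\cP),\qquad \lambda_j^2(\cE_j-e_j)\quad(j\text{ odd}).
\]
When $\e=0$, they are $\tO(h^2)$ by Lemma~\ref{le:static}. As long as \eqref{eps} holds, their differentials with respect to $(x,x',x'')$ are, up to $o(1)$ and respectively,
\[
\|\Lambda Q\|_{L^2}^2\,dx_j',\qquad \|y\Lambda Q\|_{L^2}^2\,dx''_j,\qquad \|Q\|_{L^2}^2\,dx_j,\qquad -\|Q\|_{L^2}^2\,(dx_j+dx_{j+1}),
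\]
with the convention $dx_{K+1}=0$. This linear system is invertible. By the contraction principle, for $n$ large there is a solution of size $\tO(h^2)$, which is continuous in $\xi$.

By \eqref{I}, the actual value of $I$ differs from its target by $\tO(\eta)$. This changes $X$ by $\tO(\tau^{2.3})=o(\mu)$. Thus $u(t_n)\in H^\infty$, the relations \eqref{ortho} hold, and
\begin{equation}\label{init}
\|\e\|_*=\tO(h^2),\qquad \cE_j=e_j,\qquad |\tX_j^0|+|\tX_j^-|+|U-\xi|=o(1)\qquad\text{at }t=t_n .
\end{equation}

Let $u$ be the corresponding solution of \eqref{gkdv} for $t\ge t_n$. As long as \eqref{adm} and \eqref{eps} hold, the Jacobian of the two orthogonality conditions on $v_j$, with respect to the increments $(d\lambda_j/\lambda_j,d\sigma_j/\lambda_j)$, is $\|\Lambda Q\|_{L^2}^2\mathrm{Id}+o(1)$. By the implicit function theorem, $(\lambda_j,\sigma_j)$ extend as $C^1$ functions of $t$, continuous in $\xi$, for which these conditions persist. We set $c_j=p_j$ for $j\in\cP$ and $\e=u-W$, so that \eqref{ortho} holds.

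\subsection{Bootstrap estimates}
Consider the estimates
\begin{gather}
\|\e\|_*\le\eta,\qquad |\cE_j-e_j|\le\tau\quad(j\text{ odd}),\label{B1}\\
|\nu_j|\le Z^2h,\qquad |\tX_j^0|\le1,\qquad |\tX_j^-|\le1\quad(j\in\cP),\label{B2}\\
|\tau^{-6}\lambda_K-\ell_K|+|\tau^{-1}\sigma_K-\ell_K^{-2}|\le\tau\quad\text{if $K$ is odd},\label{B3}\\
|U|\le3.\label{B4}
\end{gather}
They hold strictly at $t_n$. By \eqref{tX}, they imply $X=o(1)$ for each pair, and
\begin{equation}\label{sep}
2\mu\tau\le\sigma_j-\sigma_{j+2}\le6\mu\tau\qquad\text{if }j,\,j+2\in\cP .
\end{equation}
A single bubble lies at distance $\gtrsim\tau$ to the left of the pairs, since $\ell_K>1$. Hence the parameters are admissible, and the results of Sections~\ref{S:2} and~\ref{S:3} apply. The estimates also bound the $H^1$ norm of $u$ for each $n$, so the solution exists as long as they hold.

\begin{proposition}\label{pr:boot}
There exists $t_0>0$ such that, for every large $n$, there is $\xi$ for which \eqref{B1}--\eqref{B4} hold on $[t_n,t_0]$.
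\end{proposition}

The proof occupies the next subsection and Section~\ref{S:5}. We work on the largest interval $[t_n,T(\xi)]\subset[t_n,t_0]$ on which \eqref{B1}--\eqref{B4} hold.

\subsection{Closing the parameter estimates}

\begin{lemma}\label{le:par}
For $t_0$ small, the inequalities \eqref{B2} and \eqref{B3} are strict on $[t_n,T(\xi)]$. Moreover, $D|U|^2>0$ whenever $|U|\ge1$.
\end{lemma}

\begin{proof}
By \eqref{nu}, $|\nu_j|\lesssim Zh$.

Next, we subtract the equation of $\bar X$ from \eqref{law} and divide by $\mu$. The vector $(X-\bar X)/\mu$ is bounded, and the differential of $F+F_1$ is $F'(0)+o(1)$ on the segment from $\bar X$ to $X$. We also have $D\mu/\mu=2+o(1)$, $\hat\lambda^{-1}\cE_j=e_j+o(1)$ and $\tO(\tau^{2.3})=o(\mu)$. By the definition of $X^\sharp$,
\[
D\tX_j=\Omega\big((F'(0)-2P)\tX_j+o(1)\big).
\]
In the last two components, the contribution of $D\mu/\mu$ has been absorbed in $\Omega\,o(1)$. As in \eqref{diag}, this reads
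\[
D\tX_j^0=(M-2)\tX_j^0+o(1),\qquad D\tX_j^\pm=\varpi\big(\pm\tX_j^\pm+o(1)\big).
\]
The Duhamel formula and \eqref{init} give $|\tX_j^0|+|\tX_j^-|=o(1)$. Also, $D|U|^2=2\varpi(|U|^2+o(1))$.

For a single bubble, \eqref{mod} shows that $(\hat\sigma,\hat\lambda)=(\tau^{-1}\sigma_K,\tau^{-6}\lambda_K)$ satisfies
\[
D\hat\sigma=\hat\lambda^{-2}-\hat\sigma+O(\tau^2),\qquad D\hat\lambda=30\hat\lambda^{-3/2}\hat\sigma^2-6\hat\lambda+O(\tau^2).
\]
Its initial value $(5^{-4/13},5^{2/13})$ is an equilibrium of the main part. In logarithmic variables, the linearization there is $\big(\begin{smallmatrix}-1&-2\\12&-15\end{smallmatrix}\big)$, with eigenvalues $-3$ and $-13$. By \eqref{B3}, the quadratic terms are $O(\tau^2)$. The Duhamel formula then bounds the left-hand side of \eqref{B3} by $C\tau^2$.
\end{proof}

\section{Energy estimates}\label{S:5}

\subsection{Virial-energy estimates}
Let $B\ge2000$ be a large constant to be fixed. Set $\phi_j=2(K+1-j)$ and $\psi_j=\ell_j^2\phi_j$ for $1\le j\le K$, and $\psi_0=\psi_1+1$. Since $5^{4/13}<2$, we have $\psi_0>\psi_1>\dots>\psi_K\ge2$. Define the increasing weights
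\[
\phi=K+1+\sum_{j=1}^K\tanh\frac{Y_j}B,\qquad
\psi=\psi_K+\sum_{j=1}^K\frac{\psi_{j-1}-\psi_j}2\Big(1+\tanh\frac{Y_j-Z/2}B\Big).
\]
Both lie between $1$ and a constant depending only on $K$. The steps of $\psi$ are far from the bubbles. Precisely, for $|Y_j|\le Z/4$ and in normalized units,
\begin{equation}\label{near}
\phi=\phi_j+\tanh\frac{Y_j}B+o(1),\qquad \lambda_j^{-2}\psi=\phi_j+o(1),\qquad |\psi_x|+|\psi_t|=o(1).
\end{equation}
Set $\varphi=\lambda_*^{-2}\phi$ and
\[
f=(W+\e)^5-W^5,\qquad f_1=f-5W^4\e,\qquad f_2=\tfrac16\big((W+\e)^6-W^6-6W^5\e\big).
\]
We define
\[
\cF=\int\psi\,(\e_x^2-2f_2)+\int\varphi\,\e^2,\qquad \cD=\int\psi_x\big(\e_{xx}^2+\tfrac14\lambda_*^{-2}\e_x^2\big).
\]
Clearly $\lambda_*^2|\cF|\lesssim\|\e\|_*^2$.

\begin{proposition}\label{pr:F}
For $B$ large and then $t_0$ small, on $[t_n,T(\xi)]$,
\begin{gather}
\dot\cF+\cD\le\lambda_*^{-5}\tau^{19.8},\label{dF}\\
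\|\e\|_*^2\lesssim\lambda_*^2\cF+\tO(h^4).\label{coerF}
\end{gather}
\end{proposition}

\begin{proof}
We work in normalized units. In this proof, the terms $o(1)$ and $\tO(\cdot)$ may depend on $B$, while the constants in $O(\cdot)$ and $\lesssim$ do not. Let
\[
\cN^2=\sum_j\int(\e_x^2+\e^2)\sech^2\frac{Y_j}B .
\]
We call a quantity \emph{negligible} if it is bounded by $o(1)\cN^2+\tO(h^4)$. Since $\tau^6\eta^2\le h^4$, this is the case for $\int(o(1)\vartheta^{1/2}+\tau^6)(\e^2+\e_x^2)$.

The rescaled background is $O(\tau^3)$ on the whole line. Hence, by \eqref{W} and Lemma~\ref{le:mod}, we have $|Q_j|+|\partial_xQ_j|\lesssim\vartheta$ and
\begin{equation}\label{ptw}
\Big|W-\sum_jQ_j\Big|+\Big|W_x-\sum_j\partial_xQ_j\Big|+\Big|W_t+\sum_j\lambda_j^{-2}\partial_xQ_j\Big|+|\e|\lesssim\tau^3 .
\end{equation}

The equation of $\e$ is $\e_t+(\e_{xx}+f)_x=-\Psi$. The partial derivatives of $f_2$ with respect to $\e$ and $W$ are $f$ and $f_1$. Integrating by parts, we find $\dot\cF=T_1+T_2+T_3$, where
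\begin{align*}
T_1&=\int\Big(-\psi_x\big[(\e_{xx}+f)^2+2\e_{xx}^2\big]+(\psi_t+\psi_{xxx})\e_x^2+2\psi_xf_x\e_x-2\psi_tf_2\Big),\\
T_2&=\int\Big(-3\varphi_x\e_x^2+(\varphi_t+\varphi_{xxx})\e^2+2\varphi_x(f\e-f_2)-2(\psi W_t+\varphi W_x)f_1\Big),\\
T_3&=-2\int\Big(\psi\Psi_x\e_x+\Psi(\varphi\e-\psi f)\Big).
\end{align*}
We have $\partial_tY_j=-\lambda_j^{-2}(1+\omega_j)-6hY_j$. This equals $-\lambda_j^{-2}+o(1)$ for $|Y_j|\le Z^2$. For $|Y_j|>Z^2$, the derivatives of the $j$th terms of $\phi$ and $\psi$ are smaller than any power of $\tau$.

\smallskip\noindent\emph{Estimate for $T_1$.}
Since $\lambda_j^{-2}\ge\frac12$ and $|\psi_{xxx}|\le4B^{-2}\psi_x$, we get $\psi_t+\psi_{xxx}\le-\frac14\psi_x+\tau^6$. Next, $|f_x\e_x|+|f_2|\lesssim(\vartheta+\tau^3)^3(\e^2+\e_x^2)$, and by \eqref{near}, $(|\psi_x|+|\psi_t|)\vartheta=o(1)\vartheta^{1/2}$. So the last two terms of $T_1$ are negligible. Hence $T_1\le-\cD$ up to negligible terms.

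\smallskip\noindent\emph{Estimate for $T_2$.}
The factor $\lambda_*^{-2}$ in $\varphi$ contributes $-12h\int\phi\e^2\le0$, which we discard. By \eqref{near} and \eqref{ptw}, the rest of $T_2$ equals, up to negligible terms and $O(B^{-3})\cN^2$,
\[
-\frac1B\sum_j\int\Big[\big(3\e_x^2+\lambda_j^{-2}\e^2-5Q_j^4\e^2\big)\sech^2\frac{Y_j}B+20B\tanh\frac{Y_j}B\;Q_j^3\,\partial_xQ_j\,\e^2\Big].
\]
Let $g_j=\cT_j(\e\sech(Y_j/B))$, so that $\sum_j\|g_j\|_{H^1}^2$ is comparable to $\cN^2$. We have
\[
\Big|\cosh\frac YB-1\Big|+\Big|B\tanh\frac YB\cosh^2\frac YB-Y\Big|\lesssim B^{-2}e^{|Y|/4}.
\]
Therefore the $j$th integral is $\lambda_j^{-2}H(g_j)+O(B^{-1})\cN^2$. By \eqref{almost}, the scalar products of $g_j$ with $Q$, $\Lambda Q$ and $y\Lambda Q$ are $O(B^{-2})\cN+\tO(h^2)$. Lemma~\ref{le:coer} now gives $\kappa_1>0$, independent of $B$, such that for $B$ large and $t_0$ small,
\[
T_2\le-\frac{\kappa_1}B\cN^2+\tO(h^4).
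\]

\smallskip\noindent\emph{Estimate for $T_3$.}
We use Proposition~\ref{pr:Psi}. For $g\in\{\Lambda Q,Q'\}$, \eqref{near} and \eqref{ptw} give
\[
\int\Big(\psi\,\partial_x[g(y_j)]\,\e_x+g(y_j)(\phi\e-\psi f)\Big)=\int\e\Big(\phi_j(Lg)(y_j)+g(y_j)\tanh\frac{Y_j}B\Big)+o(1)\cN .
\]
Here $\tanh(Y_j/B)=\lambda_jy_j/B+O(B^{-3}|y_j|^3)$. Both $Lg$ and $yg$ belong to the span of $Q,\Lambda Q,y\Lambda Q$, since $yQ'=\Lambda Q-\frac12Q$. By \eqref{almost}, the right-hand side is thus $(O(B^{-3})+o(1))\cN+\tO(h^2)$. By \eqref{mod}, the coefficients $\beta_j-b_j$ and $\omega_j-\alpha c_j$ are $O(\cN)+\tO(h^2)$. The contribution of $\Psi-\Psi^\flat$ to $T_3$ is therefore $O(B^{-3})\cN^2$ up to negligible terms.

For the other part, $\|\e\|_{H^1(\Sigma)}\lesssim e^{10Z/B}\cN\lesssim\tau^{-0.05}\cN$, because $B\ge2000$. The contribution of $\Psi^\flat$ is at most
\[
\tO(h^2\tau^{-0.05})\,\cN+O(h^{10}\eta)\le\frac{\kappa_1}{2B}\cN^2+\tO(\tau^{19.9}).
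\]
Summing the three estimates, with $B$ large and then $t_0$ small, we obtain \eqref{dF}.

\smallskip\noindent\emph{Proof of \eqref{coerF}.}
By \eqref{ptw},
\[
\cF=\int\Big(\psi\e_x^2+\phi\e^2-5\psi\sum_jQ_j^4\e^2\Big)+o(1)\|\e\|_{H^1}^2 .
\]
Take a smooth partition $\sum_{j=0}^K\chi_j^2=1$ with $|\partial_x\chi_j|\lesssim B^{-1/2}$, where for $j\ge1$ the function $\chi_j$ equals $1$ on $|Y_j|\le B^{1/2}$ and is supported in $|Y_j|\le2B^{1/2}$. By \eqref{near} and the decay of $Q$,
\[
\cF\ge\|\chi_0\e\|_{H^1}^2+\sum_{j=1}^K\phi_j\big(L\cT_j(\chi_j\e),\cT_j(\chi_j\e)\big)-\big(O(B^{-1/2})+o(1)\big)\|\e\|_{H^1}^2 .
\]
By \eqref{almost}, the scalar products of $\cT_j(\chi_j\e)$ with $Q$, $\Lambda Q$ and $y\Lambda Q$ are $O(B^{-1})\|\e\|_{L^2}+\tO(h^2)$. We conclude by Lemma~\ref{le:coer}.
\end{proof}

The constant $B$ is now fixed.

\subsection{Closing the energy estimates}

\begin{lemma}\label{le:close}
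On $[t_n,T(\xi)]$, we have $\|\e\|_*\lesssim\tau^{7.4}$, and $|\cE_j-e_j|\lesssim\tau^{1.8}$ for odd $j$. In particular, the inequalities \eqref{B1} are strict for $t_0$ small.
\end{lemma}

\begin{proof}
We integrate \eqref{dF}, using $\lambda_*^{-5}\tau^{19.8}dt=\tau^{1.8}d\tau$. By \eqref{init}, $|\cF(t_n)|\lesssim\tau(t_n)^7$. With \eqref{coerF}, we obtain
\begin{equation}\label{intD}
\lambda_*^{-2}\|\e(t)\|_*^2+\int_{t_n}^t\cD\,dt'\lesssim\tau^{2.8}.
\end{equation}
This gives the first bound. Splitting $[t_n,t]$ into dyadic intervals, we also deduce from \eqref{intD} that $\int_{t_n}^t\tau^{-1}\cD\,dt'\lesssim\tau^{1.8}$.

Let $j$ be odd and $\tilde\chi=\chi(Y_j/Z)$. The local conservation of energy reads
\[
\dot\cE_j=\int\tilde\chi_t\Big(\frac{u_x^2}2-\frac{u^6}6\Big)-\int\tilde\chi_x\Big(\frac12(u_{xx}+u^5)^2+u_{xx}^2-5u^4u_x^2\Big)+\frac12\int\tilde\chi_{xxx}u_x^2 .
\]
In normalized units, the derivatives of $\tilde\chi$ are bounded and supported in $5Z\le|Y_j|\le6Z$. In this region, \eqref{loc1} gives $|u|\lesssim h$ and $|W_x|+|W_{xx}|=\tO(h^2)$. Moreover, $\psi_x\gtrsim e^{-13Z/B}\ge\tau$ there. Hence $|\dot\cE_j|\lesssim\tau^{-1}\cD+\tO(h^4)$. In the original units,
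\[
|\dot\cE_j|\lesssim\tau^{-1}\cD+\lambda_*^{-5}\tau^{19.8}.
\]
Integrating from $t_n$, where $\cE_j=e_j$, gives the second bound.
\end{proof}

\subsection{The topological argument}
We finish the proof of Proposition~\ref{pr:boot}. Fix $n$ large, and suppose that $T(\xi)<t_0$ for all $|\xi|\le2$. By Lemmas~\ref{le:par} and~\ref{le:close}, only \eqref{B4} can be saturated, so $|U(T(\xi))|=3$. Since $D|U|^2>0$ when $|U|\geq1$, the time $T(\xi)$ is the first at which $|U|=3$, and it is continuous in $\xi$.

Thus $\xi\mapsto U(T(\xi))$ is a continuous map from the ball $|\xi|\le2$ to $\RR^\cP\setminus\{0\}$. If $|\xi|=2$, then $U(t_n)=\xi+o(1)$ and $|U|$ increases on $[t_n,T(\xi)]$. The restriction of this map to the sphere $|\xi|=2$ is therefore homotopic to the identity in $\RR^\cP\setminus\{0\}$. This contradicts Brouwer's theorem, and Proposition~\ref{pr:boot} is proved.

\section{Proof of the main result}\label{S:6}

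Let $u_n=W_n+\e_n$ be the solutions on $[t_n,t_0]$ given by Proposition~\ref{pr:boot}. On each interval $[t_1,t_0]$ with $t_1>0$, they are bounded in $H^1$, and their parameters are uniformly Lipschitz by Lemma~\ref{le:mod}. After extracting a subsequence, the parameters converge locally uniformly on $(0,t_0]$. The limits satisfy \eqref{adm} and \eqref{sep}. They define a profile $W$, and $W_n(t)\to W(t)$ in $H^1$ for each $t$.

We claim that $(u_n(t_0))$ is relatively compact in $L^2$. For $d\ge1$, let $\chi_d(x)=1-\chi(x/d)$. The identity
\[
\frac d{dt}\int u_n^2\chi_d=\int\Big(-3(\partial_xu_n)^2+\frac53u_n^6\Big)\chi_d'+\int u_n^2\chi_d'''
\]
and \eqref{B1} show that, for any $t_1\in(0,t_0)$,
\[
\limsup_{n\to\infty}\int u_n^2(t_0)\chi_d\le2\int W^2(t_1)\chi_d+2\eta^2(t_1)+\frac{C(t_1)}d .
\]
The right-hand side is arbitrarily small if we take $t_1$ small and then $d$ large. Together with the $H^1$ bound, this proves the claim.

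After a further extraction, $u_n(t_0)$ converges in $H^{1/2}$ to some $u_0\in H^1$. Let $u$ be the solution of \eqref{gkdv} with $u(t_0)=u_0$. We apply the local theory of \cite{KPV} in $H^{1/2}$, using the uniform bounds on $u_n$ over each $[t_1,t_0]$. It shows that $u$ exists on $(0,t_0]$ and that $u_n(t)\to u(t)$ in $H^{1/2}$ for each $t$. By persistence of regularity, $u\in C((0,t_0],H^1)$. By weak lower semicontinuity, $\|u(t)-W(t)\|_*\le\eta$, and so
\begin{equation}\label{final}
\|u(t)-W(t)\|_{H^1}\lesssim\tau^{1.3}.
\end{equation}

It remains to read the conclusions from \eqref{W}. The asymptotics of $\lambda_j$, $\sigma_j$ and of the distances follow from \eqref{adm} and \eqref{sep}, since $Z=\frac{10}{13}|\log t|+O(1)$ and $\mu\tau/\lambda_*=\tau^{-3}/Z$.

The sum over $\cP$ in \eqref{W} is $\tO(h)$ in the norm $\|\cdot\|_*$. Moreover, $\bar r(t)\to u^*$ in $L^2$ by dominated convergence, and $\lambda_*\|\partial_x\bar r\|_{L^2}\lesssim\lambda_*^{1/2}$. With \eqref{final}, this proves the estimate on $\tilde u=u-\sum_jQ_j$.

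For fixed $d>0$, the exponential decay of $Q$, $A'$ and $\Theta-m$ gives $W(t)\to u^*$ in $H^1(|x|>d)$. By \eqref{final}, the same holds for $u(t)$.

Finally, the rescaled distances between the bubbles tend to infinity. Hence, for $i\ne j$,
\[
\int|Q_iQ_j|+\lambda_*^2\int|\partial_xQ_i\,\partial_xQ_j|\to0 .
\]
We also have $\int|Q_ju^*|\to0$ and $Q_j^2\rightharpoonup\|Q\|_{L^2}^2\delta_{x=0}$. It follows that
\[
u^2(t)\rightharpoonup K\|Q\|_{L^2}^2\delta_{x=0}+(u^*)^2,\qquad (13t)^{\frac{12}{13}}\|\partial_xu(t)\|_{L^2}^2\to\|Q'\|_{L^2}^2\sum_{j=1}^K\ell_j^{-2}.
\]
This completes the proof of Theorem~\ref{th:1}.

\end{document}
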